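# Minimax manifold estimation under large bounded noise by convex programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Genovese, Perone-Pacifico, Verdinelli and Wasserman (2012) showed that a $d$-manifold observed with tubular noise of fixed radius can be estimated at the Hausdorff rate $(\log n/n)^{2/(2+d)}$. They asked for a computationally tractable estimator with this rate, and whether one can adapt to the dimension, the reach and the noise level. We answer both questions, for every noise level below the reach. For $C^\beta$ manifolds we attain the minimax rate $(\log n/n)^{\beta/(\beta+d)}$. For additive noise uniform on a ball and manifolds of bounded reach, we show that the minimax rate is $(\log n/n)^{1/(d+1)}$. The method builds on the one-sided local polynomial fit of Jirak, Meister and Reiß.

## 1. Problem and results

### Model

Fix $1\le d<D$ and $0<\sigma<\tau$. Let $\mathcal M_2$ be the class of compact $d$-dimensional $C^2$ submanifolds of $\mathbb R^D$ without boundary that lie in the ball $\mathbb B(0,R)$ and have reach at least $\tau$.

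For $\beta>2$ put $\ell=\lceil\beta\rceil-1$. Let $\mathcal M_\beta$ consist of those $M\in\mathcal M_2$ that, near each of their points, are the graph over the tangent ball of radius $\tau/8$ of a function with $C^{\ell,\beta-\ell}$ norm at most $L$.

Write $\delta(y)=\operatorname{dist}(y,M)$ and $S=\{\delta\le\sigma\}$. We observe i.i.d. points $X_1,\dots,X_n$ whose law $Q$ satisfies, for some $\alpha,q_0>0$,
$$Q(S)=1,\qquad Q(dy)\ge q_0\,(\sigma-\delta(y))^{\alpha-1}dy\quad\text{on }\{\delta<\sigma\}.\tag{$Q_\alpha$}$$
The main examples, verified in Section 2, are these.

- **(U)** $X$ is uniform on the tube $S$. Here $\alpha=1$.
- **(P)** $X=Y+Z$, with $Y$ uniform on $M$ and $Z$ uniform on the normal ball of radius $\sigma$ at $Y$. Here $\alpha=1$.
- **(A)** $X=Y+Z$, with $Y$ uniform on $M$ and $Z$ independent and uniform on $\mathbb B(0,\sigma)$. Here $\alpha=1+d/2$.

The loss is the Hausdorff distance $d_H$.

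### Best previous results

Genovese et al. [8] obtained the rate $(\log n/n)^{2/(2+d)}$ over $\mathcal M_2$ in model (P), by sieve maximum likelihood over a net of manifolds. They proved the lower bound $n^{-2/(2+d)}$ using uniform laws on tubes. Kim and Zhou [12] later obtained lower bounds for manifold estimation that include the logarithm.

The practical estimator in [8] has rate $(\log n/n)^{1/D}$. Section 6 of that paper says: "Perhaps the most important open question is to find a computationally tractable estimator that achieves the optimal rate." It also asks for adaptation to $d$, the reach and $\sigma$, and raises the case of spherically symmetric noise.

Later work gives the following.

- Aamari and Levrard [1] proved the lower bound $n^{-k/(k+d)}$ for $C^k$ manifolds under centred perpendicular noise of fixed size. Their upper bounds, like those of Puchkin and Spokoiny [14], require $\sigma\to0$.
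- Aaron, Cholaquidis and Cuevas [2] allow fixed $\sigma$, with exponents that depend on $D$.
- Aizenbud and Sober [3] give an algorithm for model (U). Up to logarithms, its rates are $n^{-k/(2k+d)}$ for a point of $M$ and $n^{-(k-1)/(2k+d)}$ for a tangent space. It requires $\tau/\sigma$ to be large, and takes $d$ and bounds on $\tau,\sigma$ as inputs. They note that the bound of [1] has not been shown to be achievable beyond $k=2$.

I know of no earlier minimax rate for model (A).

### New results

Put
$$h_\beta=(\log n/n)^{1/(\alpha\beta+d)}.$$
Constants $c,C$ depend only on $D,d,\sigma,\tau,R,L,\alpha,\beta,q_0$. All statements are for $n$ larger than a constant of this kind.

**Theorem 1.** Let $\beta\ge2$. There is an estimator $\widehat M$, whose only inputs are the sample, $\alpha$ and $\beta$, with the following properties.

1. For all $M\in\mathcal M_\beta$ and all $Q$ satisfying $(Q_\alpha)$,
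$$d_H(\widehat M,M)\le Ch_\beta^\beta=C(\log n/n)^{\beta/(\alpha\beta+d)},$$
with probability at least $1-n^{-\beta}$, and also in expectation.
2. $\widehat M$ is a finite union of polynomial patches. With the same probability, their tangent spaces approximate those of $M$ uniformly to within $Ch_\beta^{\beta-1}$.
3. $\widehat M$ is computed by $O(Dn+n\log^3n)$ linear, convex quadratic or second-order cone programs. For fixed $\beta$ the running time is polynomial in $n$ and $D$ jointly.

**Theorem 2.** Let $R$ and $L$ be sufficiently large in terms of $D,\tau,\beta$. Then every estimator has maximal expected loss at least

- (a) $c(\log n/n)^{\beta/(\beta+d)}$ in model (U) over $\mathcal M_\beta$, for each $\beta\ge2$;
- (b) $c(\log n/n)^{1/(d+1)}$ in model (A) over $\mathcal M_2$.

Both bounds match Theorem 1. With $\alpha=1$ and $\beta=2$, Theorem 1 answers the tractability and adaptation questions of [8]. For $\beta>2$ it improves the exponent $\beta/(2\beta+d)$ of [3] to the optimal $\beta/(\beta+d)$, uniformly over the manifold and for all $\sigma<\tau$. No novelty is claimed for Theorem 2(a) at $\beta=2$.

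**Scope.** The constants and the threshold on $n$ may grow rapidly with $D$. As in [8], the patches are not glued together. Models (P) and (U) differ by a curvature-dependent Jacobian: Theorem 1 covers both, but I claim no lower bound for (P) alone. Arbitrary centred noise, as allowed in [1], need not satisfy $(Q_\alpha)$.

### The idea

Jirak, Meister and Reiß [11, Theorem 3.1] fit a local polynomial lying above one-sided regression data. They bound its error deterministically by the bias plus the largest gap between the data and the boundary in finitely many cells. (See [15] for several covariates.) We treat the boundary of $S$ as a frontier seen from all normal directions at once. A cell has tangential width $h$, depth $t$ and *constant* angular width. Its mass is at least of order $h^dt^\alpha$, whatever $D$ is.

The new difficulty is that the covariates, namely the projections of the data onto $M$, are unobserved. We therefore first enclose the data in a hyperboloid, which needs no shrinking window. This fitting problem is not convex, but we show that its objective is close to a convex function. For $\beta>2$ we then refine the result by enclosing the data in polynomial tubes.

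## 2. Geometry and sampling

Let $T_p$ be the tangent space at $p\in M$, let $\Pi_p$ be the orthogonal projector onto it, and let $\pi$ be the nearest-point map. We use the following standard facts [7, 13].

- For $p,q\in M$, $|(I-\Pi_p)(q-p)|\le|q-p|^2/(2\tau)$. The second fundamental form has norm at most $1/\tau$.
- Within distance $c$ of $p$, the manifold is a graph over any $d$-plane at angle at most $c$ from $T_p$. The graph function has $C^2$ norm at most $C$, and $C^{\ell,\beta-\ell}$ norm at most $C$ if $M\in\mathcal M_\beta$.
- $\operatorname{vol}M\asymp1$, and $\operatorname{vol}(M\cap\mathbb B(p,s))\asymp s^d$ for $s\le\sigma$. The map $(p,\zeta)\mapsto p+\zeta$, with $\zeta\in T_p^\perp$ and $|\zeta|\le\sigma$, is a bijection onto $S$ with Jacobian in $[(1-\sigma/\tau)^d,2^d]$.

The first fact gives, for $\zeta\in T_p^\perp$ with $|\zeta|\le\tau$ and $q\in M$,
$$(1-|\zeta|/\tau)\,|q-p|^2\le|p+\zeta-q|^2-|\zeta|^2\le2|q-p|^2.\tag1$$
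In particular $\delta(p+\zeta)=|\zeta|$.

The third fact gives $(Q_1)$ for (U) and (P). In (A), the density at $y$ is proportional to $\operatorname{vol}(M\cap\mathbb B(y,\sigma))$. By (1) this set contains all $q\in M$ with $2|q-\pi(y)|^2\le\sigma^2-\delta(y)^2$, which gives $(Q_{1+d/2})$.

Put $\tau_1=(\sigma+\tau)/2$ and $\lambda_0=(1-\tau_1/\tau)^{-1}$. For fixed $p\in M$ define
$$\Psi(v)=|v|^2-\delta(p+v)^2=\max_{q\in M}\big\{2\langle v,q-p\rangle-|q-p|^2\big\}.$$
As a maximum of affine functions, $\Psi$ is convex. This is a classical observation of Asplund.

**Lemma 1.** Let $\zeta,\zeta'\in T_p^\perp$ with $|\zeta|\le\tau_1$, and let $w,w'\in T_p$.

- (a) $0\le\Psi(\zeta+w)\le\lambda_0|w|^2$. Every point $q\in M$ nearest to $p+\zeta+w$ satisfies $|q-p|\le2\lambda_0|w|$.
- (b) $\Psi(\zeta'+w')\ge\Psi(\zeta+w)-C|\zeta'-\zeta||w|^2-C|w'-w||w|$.
- (c) $\Psi(\zeta+w)\ge|w|^2/8$ if $|w|\le c$.

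*Proof.* For $v=\zeta+w$, the expression in braces vanishes at $q=p$ and is at most $2|w||q-p|-|q-p|^2/\lambda_0$. This gives (a).

For (b), insert the maximiser $q$ for $\zeta+w$ into the maximum defining $\Psi(\zeta'+w')$. Then use (a) and $|\langle\zeta'-\zeta,q-p\rangle|\le|\zeta'-\zeta||q-p|^2/(2\tau)$.

For (c), take $q\in M$ with $\Pi_p(q-p)=w/8$ and $|q-p|\le|w|/4$. The braces are then at least $|w|^2/4-2|q-p|^2\ge|w|^2/8$. ∎

Set $r=\exp(-\sqrt{\log n})$. It tends to zero more slowly than any negative power of $n$. The next lemma is the only probabilistic step in the upper bound.

**Lemma 2.** There is an event $\Omega$ of probability at least $1-n^{-\beta}$ on which all $X_i$ lie in $S$ and the following hold.

(a) Every point of $S$ is within $r^2$ of an observation.

(b) For $0<\eta\le\frac12\min(\sigma,\tau-\sigma)$ there are constants $c_\eta,C_\eta$ with the following property. Let $p\in M$ and $\zeta\in T_p^\perp$ with $|\zeta|=\sigma$. Let $|x-p|\le c_\eta$, and let $\Pi$ be an orthogonal projector with $\|\Pi-\Pi_p\|\le c_\eta$. Let $h,t\in(0,c_\eta]$ satisfy $h^dt^\alpha\ge C_\eta\log n/n$. Then for some $i$,
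$$|\Pi(X_i-x)|\le h,\qquad|X_i-p-\zeta|\le\eta,\qquad\delta(X_i)\ge\sigma-t.$$

*Proof.* Consider the sets $\{P_1\le0\}\cap\{P_2\le0\}\cap\{\sigma-t\le\delta\le\sigma\}$, where $P_1,P_2$ are polynomials of degree at most two and $t\ge0$. The last factors form a nested family, so this class has VC dimension at most some $V=V(D)$.

By the $\epsilon$-net theorem [10], for $\gamma\ge8/n$ the probability that some member of mass at least $\gamma$ contains no observation is at most $2(2n+1)^V2^{-\gamma n/2}$. Take $\gamma=C\log n/n$. It remains to bound the relevant masses from below.

(a) For $y\in S$, the ball $\mathbb B(y,r^2)$ contains a ball of radius $r^2/4$ on which $\delta\le\sigma-r^2/4$. Its mass is at least $cr^{2D+2\alpha}\ge\gamma$.

(b) Use cylindrical coordinates $y=x+w+\rho\nu$. Here $w\in\operatorname{ran}\Pi$ with $|w|\le h$, $|\rho-\sigma|\le\eta/2$, and $\nu\in\ker\Pi$ is a unit vector with $|\sigma\nu-\zeta|\le\eta/16$. If $c_\eta$ is small, these $\nu$ have spherical measure bounded below in terms of $\eta$ (counting measure if $D-d=1$). Moreover $|y-p-\rho\zeta/\sigma|\le\eta/4$, so
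$$|y-p-\zeta|\le\eta,\qquad|\delta(y)-\rho|\le\eta/4.$$
For fixed $(w,\nu)$, the 1-Lipschitz function $\rho\mapsto\delta(y)$ therefore crosses $[\sigma-t,\sigma-t/2]$. It lies in that interval on a set of length at least $t/2$, where the density is at least $ct^{\alpha-1}$. So the set in (b) has mass at least $c'_\eta h^dt^\alpha\ge\gamma$. ∎

In Sections 3–5 we work on $\Omega$.

## 3. Step 1: a rough pilot

As in [8] and [2], we first look for observations far from the boundary of $S$. Let $e_1,\dots,e_D$ be the standard basis.

1. Call $X_i$ *exposed* if one of the $2D$ points $X_i\pm(r/2)e_j$ lies outside $\operatorname{conv}\{X_k:|X_k-X_i|\le r\}$.
2. Let $d_i$ be the distance from $X_i$ to the exposed points. Put $\hat\sigma=\max_id_i$ and $\mathcal Z=\{X_i:d_i\ge\hat\sigma-2r\}$.
3. For $\xi\in\mathcal Z$ let $V_\xi=\{\xi'-\xi:\xi'\in\mathcal Z,\ |\xi'-\xi|\le\sqrt r\}$. As long as some vector of $V_\xi$ is farther than $\sqrt r/4$ from the span of those already chosen, choose one. Let $\widehat T_\xi$ be the final span.

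**Lemma 3.** We have $|\hat\sigma-\sigma|\le2r$. Every point of $M$ is within $r^2$ of $\mathcal Z$. For every $\xi\in\mathcal Z$,
$$\delta(\xi)\le4r,\qquad\dim\widehat T_\xi=d,\qquad\angle(\widehat T_\xi,T_{\pi(\xi)})\le C\sqrt r.$$

*Proof.* Call $\sigma-\delta$ the depth. If $X_i$ has depth at least $r$, then $\mathbb B(X_i,r)\subset S$. For each unit vector $v$, some observation lies within $r^2$ of $X_i+(r-r^2)v$. The convex hull thus contains $\mathbb B(X_i,r-2r^2)$, and $X_i$ is not exposed.

Suppose $X_i$ has depth at most $r^2$. Write $X_i=p+\rho\nu$ with $p=\pi(X_i)$ and $\rho=\delta(X_i)$. Every $y\in S$ satisfies $|y-p-\tau\nu|\ge\tau-\sigma$. Expanding the square gives $\langle y-X_i,\nu\rangle\le Cr^2$ when $|y-X_i|\le r$. Some coordinate of $\nu$ has modulus at least $D^{-1/2}$, so $X_i$ is exposed.

Depth is 1-Lipschitz. Each point of $S$ is at distance equal to its depth from $\{\delta=\sigma\}$. With Lemma 2(a), this gives
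$$\sigma-\delta(X_i)-r\le d_i\le\sigma-\delta(X_i)+r^2.$$
Hence $\sigma-r-r^2\le\hat\sigma\le\sigma+r^2$. It follows that $\mathcal Z$ contains every observation with $\delta\le r^2$ and none with $\delta>4r$.

Let $T=T_{\pi(\xi)}$. Every vector of $V_\xi$ is within $Cr$ of $T$. For every unit $v\in T$, some vector of $V_\xi$ is within $Cr$ of $(\sqrt r/2)v$. The chosen vectors, divided by $\sqrt r$, have length at most $1$ and Gram–Schmidt pivots at least $1/4$. So every unit vector of $\widehat T_\xi$ is a combination of them with bounded coefficients, and is within $C\sqrt r$ of $T$.

This forces $\dim\widehat T_\xi\le d$. If the inequality were strict, some unit $v\in T$ would be orthogonal to $\widehat T_\xi$, and the selection would not have stopped. ∎

The algorithm now knows $d$. In model (A) it can therefore set $\alpha=1+d/2$ itself.

## 4. Step 2: enclosing hyperboloids

### The estimator

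Put $\varepsilon=h_2^2$. Take a maximal $r$-separated subset of $\mathcal Z$. At each of its points $\xi$, use orthonormal coordinates $y=(u,z)\in\widehat T_\xi\oplus\widehat T_\xi^\perp$ with origin $\xi$. Write $v_z$ for the second component of a vector $v$.

The *base points* of this chart are the $u_0\in h_2\mathbb Z^d$ with $|u_0|_\infty\le3r$. There are at most $Cr^{-d}$ charts, and hence at most $Ch_2^{-d}\le n$ base points in all.

Fix a base point. Let $\Theta$ be the box of pairs $\theta=(a,B)\in\mathbb R^{D-d}\times\mathbb R^{(D-d)\times d}$ with entries in $[-r^{1/3},r^{1/3}]$. Matrices carry the Frobenius norm. Put
$$x_a=(u_0,a),\qquad E_B=\begin{pmatrix}I_d\\B\end{pmatrix},\qquad I_\xi=\{i:|X_i-\xi|\le\hat\sigma+r^{1/4}\}.$$
For $\lambda\ge1$ define
$$F_i(\theta)=|X_i-x_a|^2-\lambda\,|E_B^{\mathsf T}(X_i-x_a)|^2,\qquad J_\lambda(\theta)=\max_{i\in I_\xi}F_i(\theta).$$

We apply the prox-linear method (see [6]). Set $\Lambda=\lambda(\hat\sigma+3)^2$, start from $\theta_0=0$, and solve the convex quadratic programs
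$$\theta_{k+1}=\operatorname*{argmin}_{\theta\in\Theta}\Big\{\max_{i\in I_\xi}\big[F_i(\theta_k)+\langle\nabla F_i(\theta_k),\theta-\theta_k\rangle\big]+\Lambda|\theta-\theta_k|^2\Big\}.\tag2$$
Let $\theta^\lambda$ be the iterate after $\lceil\log^2n\rceil$ steps. Among the powers of two in $[1,\log n]$, choose $\hat\lambda$ to minimise
$$J_\lambda(\theta^\lambda)+\lambda^2\varepsilon,$$
and put $(\hat a,\widehat B)=\theta^{\hat\lambda}$.

For $\beta=2$, $\widehat M$ is the union over all base points of the patches
$$\{(u,\hat a+\widehat B(u-u_0)):|u-u_0|_\infty\le h_2\}.$$

### A convex model of the objective

By Lemma 3, $M$ is a graph $z=g(u)$ near $\xi$. Put $p=(u_0,g(u_0))$ and $\theta_*=(a_*,B_*)=(g(u_0),g'(u_0))$. Then $|a_*|\le Cr$ and $|B_*|\le C\sqrt r$, so $\theta_*\in\Theta$. For $\theta\in\Theta$ write
$$\Delta a=a-a_*,\qquad\Delta B=B-B_*,\qquad e=e(\theta)=|\Delta a|+|\Delta B|^2.$$
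Note that $|\theta-\theta_*|^2\le e\le Cr^{1/3}$.

Let $E_*=E_{B_*}$. The map $E_*^{\mathsf T}$ vanishes on $T_p^\perp$, and $|w|\le|E_*^{\mathsf T}w|\le2|w|$ on $T_p$. For $y=p+\zeta'+w'$ with $\zeta'\in T_p^\perp$ and $w'\in T_p$, we have the exact identities
$$|y-x_a|^2=\delta(y)^2+\Psi(\zeta'+w')-2\langle\Delta a,(\zeta'+w')_z\rangle+|\Delta a|^2,\tag3$$
$$E_B^{\mathsf T}(y-x_a)=E_*^{\mathsf T}w'+\Delta B^{\mathsf T}(\zeta'+w')_z-B^{\mathsf T}\Delta a.\tag4$$

For $s\in\mathbb R^d$ and $\zeta\in T_p^\perp$ with $|\zeta|=\sigma$, let $w=w(\zeta,s,\theta)\in T_p$ solve $E_*^{\mathsf T}w=s-\Delta B^{\mathsf T}\zeta_z$. Define
$$H(\zeta,s,\theta)=\Psi(\zeta+w)-2\langle\Delta a,\zeta_z\rangle.$$
Let $\lambda_*$ be the power of two in $[4\lambda_0,8\lambda_0)$, and set
$$K(\theta)=\sup_{\zeta,s}\big\{H(\zeta,s,\theta)-\lambda_*|s|^2\big\}.$$

**Lemma 4.** The function $K$ is convex, and for some constant $c_0>0$,
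$$c_0e\le\max_\zeta H(\zeta,0,\theta)\le K(\theta)\le Ce\qquad(\theta\in\Theta).$$
The supremum defining $K$ is attained, with $|s|^2\le Ce$.

*Proof.* The vector $w$ is affine in $\theta$ and $\Psi$ is convex. So $H$ and $K$ are convex in $\theta$.

By Lemma 1(c),
$$H(\zeta,0,\theta)\ge|\Delta B^{\mathsf T}\zeta_z|^2/32-2\langle\Delta a,\zeta_z\rangle.$$
Since $T_p^\perp=\{(-B_*^{\mathsf T}z,z)\}$, the vector $\zeta_z$ can have any direction, and $|\zeta_z|\ge\sigma/2$. Pointing it along $-\Delta a$ gives $H\ge\sigma|\Delta a|$. Pointing it along a top left singular vector of $\Delta B$, with the sign that makes $\langle\Delta a,\zeta_z\rangle\le0$, gives $H\ge c|\Delta B|^2$. This proves the lower bound.

By Lemma 1(a), $H\le2\lambda_0|s|^2+Ce$. Thus $H-\lambda_*|s|^2\le Ce-2\lambda_0|s|^2$, which proves the rest. ∎

**Lemma 5.** The following hold uniformly in $\theta\in\Theta$.

- (a) For all $\lambda\ge1$, $J_\lambda(\theta)-\sigma^2\ge ce-C\lambda\varepsilon$, where $c,C$ do not depend on $\lambda$.
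- (b) For each fixed $\eta>0$ and large $n$, $|J_{\lambda_*}(\theta)-\sigma^2-K(\theta)|\le\eta e+C_\eta\varepsilon$.

*Proof. Lower bounds.* Fix a small $\eta$ and a pair $(\zeta,s)$ with $|s|^2\le Ce$. Put $w=w(\zeta,s,\theta)$, so that $|w|\le C\sqrt e$. Apply Lemma 2(b) with $\Pi$ the projector onto $\operatorname{ran}E_B$ and
$$x=x_a+E_B(E_B^{\mathsf T}E_B)^{-1}s,\qquad t=\varepsilon,\qquad h=C_\eta^{1/d}\sqrt\varepsilon.$$
We obtain an observation $y=X_i=p+\zeta'+w'$ with
$$|E_B^{\mathsf T}(y-x_a)-s|\le2h,\qquad|\zeta'+w'-\zeta|\le\eta,\qquad\delta(y)\ge\sigma-\varepsilon.$$
By (4),
$$|w'-w|\le2h+\eta\sqrt e+e\le2h+2\eta\sqrt e.$$
Lemma 1(a) gives $|y-p|^2\le\sigma^2+\lambda_0|w'|^2\le\sigma^2+Cr^{1/3}$. Since $|p-\xi|\le Cr$, it follows that $i\in I_\xi$.

Now use (3), Lemma 1(b) and $h\sqrt e\le\eta e+h^2/\eta$. They give, for every $\lambda\ge1$,
$$J_\lambda(\theta)\ge F_i(\theta)\ge\sigma^2+H(\zeta,s,\theta)-\lambda(|s|+2h)^2-C\eta e-C'_\eta\varepsilon,\tag5$$
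where $C$ does not depend on $\eta$ or $\lambda$.

For (a), take $s=0$, take $\zeta$ from Lemma 4, and fix $\eta$ with $C\eta\le c_0/2$. For the lower half of (b), take the maximiser defining $K$. Use $\lambda_*(|s|+2h)^2\le\lambda_*|s|^2+C\eta e+C''_\eta\varepsilon$, and rescale $\eta$.

*Upper bound in (b).* Let $\lambda=\lambda_*$, and let $y=X_i=p+\zeta'+w'$ with $i\in I_\xi$. Then $|\zeta'|\le\tau_1$. Since $K\ge0$, we may assume $F_i(\theta)\ge\sigma^2$.

By (4), $|E_B^{\mathsf T}(y-x_a)|^2\ge|w'|^2/2-Ce$. With (3) and Lemma 1(a), this gives
$$\sigma^2\le F_i(\theta)\le\delta(y)^2-\lambda_0|w'|^2+Ce.$$
As $\delta(y)\le\sigma$, we get $|w'|^2\le Ce$ and $\sigma^2-\delta(y)^2\le Ce$. Therefore
$$|\zeta'|^2=\delta(y)^2+\Psi(\zeta'+w')-|w'|^2=\sigma^2+O(e).$$

Put $\zeta=\sigma\zeta'/|\zeta'|$ and $s=E_*^{\mathsf T}w'+\Delta B^{\mathsf T}\zeta_z$. Then $w(\zeta,s,\theta)=w'$, $|\zeta-\zeta'|\le Ce$ and $|s|\le C\sqrt e$. By (4), $|E_B^{\mathsf T}(y-x_a)-s|\le Ce$. By Lemma 1(b), $\Psi(\zeta'+w')\le\Psi(\zeta+w')+Ce^2$. Substituting in (3),
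$$F_i(\theta)\le\sigma^2+H(\zeta,s,\theta)-\lambda_*|s|^2+Ce^{3/2}\le\sigma^2+K(\theta)+\eta e.\qquad∎$$

### Convergence and adaptation

**Proposition 6.** At every base point, $|\hat a-g(u_0)|+|\widehat B-g'(u_0)|^2\le C\varepsilon$.

*Proof.* On $\Theta$ we have $|B|\le1$ and $|X_i-x_a|\le\rho:=\hat\sigma+1$ for $i\in I_\xi$. The second derivative of $F_i$ in any unit direction is then bounded in modulus by
$$2+\lambda(2\rho^2+2+2\sqrt2\rho)\le2\Lambda.$$
So $F_i$ differs from its linearisation at $\theta_k$ by at most $\Lambda|\theta-\theta_k|^2$, and (2) implies
$$J_\lambda(\theta_{k+1})\le J_\lambda(\theta)+2\Lambda|\theta-\theta_k|^2\qquad(\theta\in\Theta).$$

Take $\lambda=\lambda_*$, so that $\Lambda\le C$. Take $\theta=(1-t)\theta_k+t\theta_*$, and write $K_k=K(\theta_k)$. By Lemma 4,
$$K(\theta)\le(1-t)K_k,\qquad e(\theta)\le e(\theta_k)\le K_k/c_0.$$
Lemma 5(b), applied on both sides, gives
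$$(1-\eta/c_0)K_{k+1}\le\big(1-t+(\eta+2\Lambda t^2)/c_0\big)K_k+2C_\eta\varepsilon.$$
Fix a constant $t\in(0,1)$ with $4\Lambda t\le c_0$, and put $\eta=c_0t/8$. Then $K_{k+1}\le(1-t/4)K_k+C\varepsilon$. After $\lceil\log^2n\rceil$ steps, $K_k\le C\varepsilon$, and hence $J_{\lambda_*}(\theta^{\lambda_*})\le\sigma^2+C\varepsilon$.

By Lemma 5(a) and the choice of $\hat\lambda$,
$$c\,e(\theta^{\hat\lambda})-C\hat\lambda\varepsilon+\hat\lambda^2\varepsilon\le J_{\lambda_*}(\theta^{\lambda_*})-\sigma^2+\lambda_*^2\varepsilon\le C'\varepsilon.$$
Since $C\hat\lambda-\hat\lambda^2\le C^2/4$, the claim follows. ∎

By Taylor's formula, each affine patch differs from $g$ by at most $Ch_2^2$ on its cube, and its slope differs from $g'$ by at most $Ch_2$. Every point of $M$ is within $2r$ of a chart origin, so it lies on the graph over one of the cubes. This proves both error bounds of Theorem 1 on $\Omega$ when $\beta=2$.

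## 5. Step 3: enclosing polynomial tubes

Let $\beta>2$ and $h=h_\beta$. Then $h_2=o(h)$ and $h^{\beta-1}=o(h)$.

### The estimator

Call the points $(u_0,\hat a)$ from Step 2 *centres*. For each $i$, let $x^{(i)}$ be a centre nearest to $X_i$ among all charts.

Fix a base point $u_0$ with centre $x$, and write $X_i=(u_i,z_i)$ in its chart. Put
$$I=\{i:|x^{(i)}-x|\le h\},\qquad U=\{u:|u-u_0|\le2h\}.$$
For $i\in I$, initialise $v_i$ as the $u$-coordinate of $x^{(i)}$. Repeat the following two steps $\lceil\log^2n\rceil$ times.

- **Fit.** Choose $P$ to minimise $\max_{i\in I}|X_i-(v_i,P(v_i))|$. The minimum is over polynomial maps $P:\mathbb R^d\to\mathbb R^{D-d}$ of degree at most $\ell$ whose coefficients in the variable $(u-u_0)/h$ lie in $[-1,1]$.
- **Project.** For each $i\in I$, update $v_i$ by applying $\lceil\log^2n\rceil$ times the map
$$v\mapsto\operatorname{proj}_U\big(u_i+P'(v)^{\mathsf T}(z_i-P(v))\big).$$

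The estimator $\widehat M$ is the union of the graphs of the final polynomials over the cubes $|u-u_0|_\infty\le h_2$. Alternating between fitting and projecting goes back to principal curves [9], and related iterations appear in [3, 14].

### Analysis

Every centre is within $C\varepsilon$ of $M$, and every point of $M$ is within $Ch_2$ of a centre. The upper bound in (1) therefore gives $|X_i-x^{(i)}|^2\le\delta(X_i)^2+C\varepsilon$. The same estimate holds with $\pi(x^{(i)})$ in place of $x^{(i)}$. The lower bound in (1) then yields
$$|x^{(i)}-\pi(X_i)|\le Ch_2.\tag6$$

Put $G(u)=(u,g(u))$. For $i\in I$, (6) shows that $\pi(X_i)=G(v_i^*)$ with $v_i^*\in U$. Let $\chi=\max_{i\in I}|v_i-v_i^*|$. Initially $\chi\le Ch_2$. Also $\sup_U|g'|=o(1)$.

The next lemma is the analogue of [11, Theorem 3.1].

**Lemma 7.** There is a constant $c_1>0$ such that, if $\chi\le c_1h$, the Fit step returns $P$ with
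$$\sup_U|\nabla^j(P-g)|\le Ch^{-j}(h^\beta+\chi^2),\qquad0\le j\le\ell.$$

*Proof.* Let $P_*$ be the Taylor polynomial of $g$ at $u_0$ of degree $\ell$. It is admissible, and $\sup_U|\nabla^j(P_*-g)|\le Ch^{\beta-j}$. By (1), $|X_i-G(v_i)|^2\le\sigma^2+C\chi^2$. Comparing $P$ with $P_*$ gives
$$\max_{i\in I}|X_i-(v_i,P(v_i))|\le\sigma+C(h^\beta+\chi^2).\tag7$$

Let $W=P-P_*$, and let $\mu=|W(\bar u)|$ be the maximum of $|W|$ on $\{|u-u_0|\le h/4\}$. Equivalence of norms on polynomials, after rescaling, gives $\sup_U|\nabla^jW|\le C\mu h^{-j}$. It remains to bound $\mu$.

Put $q=G(\bar u)$. Since $g'(\bar u)=o(1)$, there is a unit vector $\nu\in T_q^\perp$ with $-\langle\nu_z,W(\bar u)\rangle\ge0.9\mu$. Apply Lemma 2(b) centred at $q$, with projector $\Pi_q$, direction $\zeta=\sigma\nu$, a fixed $\eta\le\sigma/100$, width $\kappa h$ and depth $C_\kappa h^\beta$. By Lemma 1(a), the resulting observation satisfies $|\pi(X_i)-q|\le2\lambda_0\kappa h$.

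If the constant $\kappa$ is small, (6) gives $i\in I$. Moreover $|v_i-\bar u|\le(2\lambda_0\kappa+c_1)h$. For small $\kappa$ and $c_1$ we thus have $|W(v_i)-W(\bar u)|\le\mu/10$.

The vector $Y=X_i-G(v_i)$ satisfies $|Y|\ge\delta(X_i)\ge\sigma-Ch^\beta$, and $Y/|Y|$ is within $1/10$ of $\nu$. Taking the inner product with $Y/|Y|$ gives
$$|X_i-(v_i,P(v_i))|\ge|Y|+0.7\mu-Ch^\beta\ge\sigma+0.7\mu-C'h^\beta.$$
With (7), this gives $\mu\le C(h^\beta+\chi^2)$. ∎

To analyse the Project step, consider the ideal map
$$\phi_i(v)=u_i+g'(v)^{\mathsf T}(z_i-g(v)).$$
It fixes $v_i^*$, because $X_i-G(v_i^*)$ is normal to $M$. Its derivative is $\langle g''(v),z_i-g(v)\rangle-g'(v)^{\mathsf T}g'(v)$.

On $U$ we have $|z_i-g(v)|\le\sigma+o(1)$. For a unit vector $b\in\mathbb R^d$, the normal component of $(0,g''(v)[b,b])$ is the second fundamental form evaluated at $G'(v)b$. Since $g'=o(1)$, it follows that $|g''(v)[b,b]|\le(1+o(1))/\tau$. So $\phi_i$ has Lipschitz constant at most $\tau_1/\tau<1$ on $U$.

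By Lemma 7, the implemented map differs from $\operatorname{proj}_U\circ\phi_i$ by at most $C(h^\beta+\chi^2)/h$ on $U$. After the Project step, the new error $\chi^+$ therefore satisfies
$$\chi^+\le C\frac{h^\beta+\chi^2}{h}+4h(\tau_1/\tau)^{\log^2n}\le C_2\Big(h^{\beta-1}+\frac{\chi^2}{h}\Big).$$
Both the initial error and $h^{\beta-1}$ are $o(h)$. By induction, $\chi\le\min\{c_1,1/(2C_2)\}h$ in every round, and
$$\chi^+\le\chi/2+C_2h^{\beta-1}.$$
In the last round $\chi\le Ch^{\beta-1}$, so $\chi^2\le Ch^\beta$. Lemma 7 with $j=0,1$ now gives both error bounds of Theorem 1 on $\Omega$.

## 6. End of the proof of Theorem 1

To define the estimator on every sample, output $\{X_1\}$ if a step is undefined, if the spaces $\widehat T_\xi$ do not share a dimension in $\{1,\dots,D-1\}$, or if there are more than $n$ base points. None of this happens on $\Omega$. The box constraints keep the output within a bounded distance of the sample. So $\Omega^c$ contributes at most $Cn^{-\beta}\le Ch_\beta^\beta$ to the expected loss.

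The algorithm solves the following programs. Each has at most $n$ constraints, apart from bounds on the variables.

| Step | Type | Number of programs | Variables |
|---|---|---|---|
| 1 | linear (separating hyperplane) | $2Dn$ | $D$ |
| 2 | convex quadratic | $O(n\log^3n)$ | $(d+1)(D-d)+1$ |
| 3 | second-order cone | $O(n\log^2n)$ | $\binom{d+\ell}{\ell}(D-d)+1$ |

In Steps 2 and 3 it suffices to find feasible points whose objective values are within $h_\beta^\beta$ of the optimum. This changes only the constants in Proposition 6 and in (7). The programs can thus be solved in polynomial time, and the remaining operations are elementary. ∎

For fixed $D$ and $\beta$, Clarkson's method [5] solves each program with an expected $O(n)$ constant-size operations. The total cost is then $n^2(\log n)^{O(1)}$.

## 7. Proof of Theorem 2

We use many independent bumps, in the spirit of Assouad's lemma [4] and of [12]. For finite measures write $\operatorname{Hel}^2(\mu,\mu')=\int(\sqrt{d\mu}-\sqrt{d\mu'})^2$.

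**Lemma 8.** Let $Q_\omega=\mu_0+\sum_{j=1}^N\mu_j^{\omega_j}$, for $\omega\in\{\pm1\}^N$, be probability measures written as sums of nonnegative measures. Suppose that $\mu_j^+$ and $\mu_j^-$ have the same mass $m_j>0$, and that
$$\operatorname{Hel}^2(\mu_j^+,\mu_j^-)\le\min\Big\{m_j,\frac{\log N}{16n}\Big\}.$$
If $\omega$ is uniform, no procedure recovers it from $n$ observations with probability greater than $\frac12+e^{-\sqrt N/8}$.

*Proof.* Reveal the component $j\in\{0,\dots,N\}$ from which each observation was drawn. These labels are independent of $\omega$. Given the labels, the problem splits into $N$ independent binary tests, the $j$th based on $n_j$ observations.

By Markov's inequality, the expected number of $j\ge1$ with $n_j>4nm_j$ is at most $N/4$. So with probability at least $1/2$, at least $N/2$ indices satisfy $n_j\le4nm_j$.

Take such an index, and put $\mathsf h^2=\operatorname{Hel}^2(\mu_j^+,\mu_j^-)$. The normalised measures have Hellinger affinity $1-\mathsf h^2/(2m_j)\ge e^{-\mathsf h^2/m_j}$. Le Cam's inequality $\int f\wedge f'\ge\frac12(\int\sqrt{ff'})^2$ shows that the Bayes error of test $j$ is at least
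$$\tfrac14e^{-2n_j\mathsf h^2/m_j}\ge\tfrac14e^{-8n\mathsf h^2}\ge\tfrac14N^{-1/2}.$$
All these tests succeed with probability at most $(1-N^{-1/2}/4)^{N/2}\le e^{-\sqrt N/8}$. ∎

### The manifolds

By dilating a fixed smooth compact manifold with a flat piece, we obtain $M_0$ of reach at least $2\tau$ containing $\{(u,0):|u|\le10\tau\}$.

Let $h\to0$, $N=\lfloor h^{-1/2}\rfloor$ and $s=\sigma/N$, so that $s\gg h$. Put $u_j=jse_1$ and $U_j=\{u\in\mathbb R^d:|u-u_j|\le h\}$ for $1\le j\le N$. Fix a smooth function $\psi$ supported in the unit ball with $0\le\psi\le\psi(0)=1$, and a unit vector $\nu_0\in\mathbb R^{D-d}$. Obtain $M_\omega$ by replacing each flat disc $U_j\times\{0\}$ with the graph of $\omega_jg_j$, where
$$g_j(u)=\gamma\,\psi((u-u_j)/h)\,\nu_0,\qquad\gamma=\kappa h^\beta.$$

The manifold $M_\omega$ is the image of $M_0$ under an ambient diffeomorphism within $C\kappa$ of the identity in $C^2$. By stability of the reach under such maps [7, Theorem 4.19], its reach is at least $\tau$ if $\kappa$ is a small constant. The Hölder norms are bounded uniformly in $h$. So $M_\omega\in\mathcal M_\beta$ when $R$ and $L$ are large.

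Distinct $M_\omega$ are at Hausdorff distance at least $\gamma$. An estimator with error below $\gamma/2$ therefore identifies $\omega$. Whenever Lemma 8 applies, the minimax risk is at least $c\gamma$.

### Model (U)

The tube $S_\omega$ is the disjoint union of its normal discs. Let $S_j^\pm$ be the union of the discs over bump $j$ with sign $\pm$. These two sets are mirror images, so $\operatorname{vol}S_\omega$ does not depend on $\omega$. Let $\mu_j^\pm$ be Lebesgue measure on $S_j^\pm$ divided by $\operatorname{vol}S_\omega$, and let $\mu_0$ be the remaining part of the uniform law. Then $m_j\asymp h^d$.

The slopes of $g_j$ are $O(h)$, so
$$S_j^\pm\subset\{|u-u_j|\le Ch,\ |z|\le\sigma+\gamma\}.$$
A point of $S_j^+$ with $|z|\le\sigma-\gamma$ remains in the tube when sign $j$ is flipped. It lies in none of the unchanged normal discs, so it lies in $S_j^-$. The same holds with the signs exchanged. Hence
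$$\operatorname{Hel}^2(\mu_j^+,\mu_j^-)\le C\operatorname{vol}(S_j^+\triangle S_j^-)\le Ch^{d+\beta}.$$
Lemma 8 applies with $h=(c\log n/n)^{1/(\beta+d)}$ and $c$ small. This proves (a).

### Model (A)

Take $\beta=2$. The area element $A_j(v)\asymp1$ of bump $j$ does not depend on its sign. The density of an observation is therefore $b+\sum_jf_j^{\omega_j}$, where
$$f_j^\pm(y)=c_*\int_{U_j}\mathbf 1\{|y-(v,\pm g_j(v))|\le\sigma\}\,A_j(v)\,dv.$$
Here $b$ is the contribution of the unchanged part of the manifold, and $c_*\asymp1$. Neither depends on $\omega$.

The supports of the $f_j^\pm$ overlap, so we share the background $b$ among them. For $y=(u,z)$ put
$$\varphi_j(y)=\tfrac12\mathbf 1\{|u-u_j|<s/2\}+\tfrac1{2N}.$$
Then $\sum_j\varphi_j\le1$. Let $\mu_j^\pm$ have density $f_j^\pm+\varphi_jb$, and let $\mu_0$ have density $(1-\sum_j\varphi_j)b$. The masses of $\mu_j^+$ and $\mu_j^-$ agree and are at least $ch^d$.

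We claim that
$$\operatorname{Hel}^2(\mu_j^+,\mu_j^-)\le Ch^{2d+2}.\tag8$$

Translate so that $u_j=0$, and put $\Delta f=|f_j^+-f_j^-|$. The Hellinger integrand is at most $\Delta f$, and also at most $(\Delta f)^2/(\varphi_jb)$. The two indicators defining $f_j^\pm$ can differ only if
$$\big||u-v|^2+|z|^2-\sigma^2\big|\le Ch^2.\tag9$$

Fix $|v|\le h$ and $\rho\ge h$. The set of $y$ satisfying (9) and $|u|\le2\rho$ has volume at most $Ch^2\rho^d$. Indeed, if $3\rho\le\sigma/2$, its $z$-sections have volume $O(h^2)$. Otherwise, use the volume $O(h^2)$ of the whole spherical shell. By Fubini's theorem,
$$\int_{|u|\le2\rho}\Delta f\le Ch^{d+2}\rho^d.\tag{10}$$
Let $C_3$ be a large constant. By (10), the region $|u|\le C_3h$ contributes at most $Ch^{2d+2}$ to (8).

Now let $|u|>C_3h$ and $\Delta f(y)\ne0$. We need two pointwise bounds.

- As $v\in U_j$ moves in the direction $u/|u|$, the quantity $|u-v|^2$ decreases at rate at least $|u|$. So (9) gives $\Delta f(y)\le Ch^{d+1}/|u|$.
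- By (9), $\sigma^2-|z|^2\ge(|u|-h)^2-Ch^2\ge|u|^2/4$. So $\mathbb B(y,\sigma)$ contains the flat disc of $M_0$ with centre $(u,0)$ and radius $|u|/2$. Since $C_3$ is large and $s\gg h$, the sets $U_k$ cover at most half of this disc. Thus $b(y)\ge c|u|^d$.

Combining these bounds with (10), the region $\rho<|u|\le2\rho$ with $\rho\ge C_3h$ contributes at most
$$\frac{Ch^{2d+3}}{\rho\,\min\varphi_j},$$
where the minimum is over that region. This minimum is at least $1/2$ when $\rho<s/4$, and at least $1/(2N)$ always. Summing over $\rho=2^kC_3h$, $k\ge0$, gives
$$Ch^{2d+2}\big(1+hN/s\big)\le C'h^{2d+2},$$
because $hN^2\le1$. This proves (8).

Lemma 8 now applies with $h=(c\log n/n)^{1/(2d+2)}$ and $c$ small. Since $\gamma=\kappa h^2$, this proves (b). ∎
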